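\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint,hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Lip}{\textnormal{Lip}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Lipschitz quotients of PI spaces and the $A_\infty$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46E36, 42B37, 28A75, 26B25}

\begin{document}

\begin{abstract}
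Every Muckenhoupt weight on $\R^n$ is doubling and supports a Poincar\'e inequality. The converse is known on the line. In higher dimensions, the solution of Cheeger's conjecture shows that a measure with these two properties is absolutely continuous, but gives no estimate.

A separate question, due to Laczkovich, asks whether every set of positive measure in $\R^n$ can be mapped onto a ball by a Lipschitz map. This is known for $n\le 2$.

We answer both questions affirmatively in all dimensions. More generally, we prove an $A_\infty$ estimate for every Lipschitz quotient map from a PI space onto $\R^n$. The proof combines Morrey's inequality with a $1$-Lipschitz map that is close to the identity and collapses a given open set of small measure to a null set. The extension to Lipschitz quotients uses a transfer of oscillation taken from work of David and Eriksson-Bique.
\end{abstract}

\maketitle

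\section{Introduction}

\subsection{Admissible measures and Muckenhoupt weights}

A Radon measure on $\R^n$ is \emph{$p$-admissible} if it is doubling and smooth functions satisfy a $p$-Poincar\'e inequality with respect to it. We call it \emph{admissible} if this holds for some $p\in[1,\infty)$. Since the work of Fabes, Kenig and Serapioni \cite{FKS}, these have been the standard hypotheses in the regularity theory of degenerate elliptic equations; see \cite{HKM,HK}.

The basic examples are Muckenhoupt's $A_p$ weights. Others come from quasiconformal Jacobians and from the strong $A_\infty$ weights of David and Semmes. These need not lie in $A_p$, but they do lie in $A_\infty=\bigcup_q A_q$, the class of weights that are absolutely continuous in a quantitative, scale-invariant sense. This raises the following question.

\begin{question}\label{q:weights}
Is every admissible measure on $\R^n$ given by an $A_\infty$ weight?
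\end{question}

For $n=1$ the answer is yes: Bj\"orn, Buckley and Keith \cite{BBK} proved that the $p$-admissible measures are exactly the $A_p$ weights. For $n\ge2$, even absolute continuity was a long-standing problem. It is a special case of Cheeger's conjecture \cite{Ch}, which De Philippis, Marchese and Rindler \cite{DMR} deduced from the structure theorem of \cite{DR}. That argument takes place at a typical point of the singular part, and so yields no bound at a prescribed scale.

Bate and Orponen \cite{BO}, in the plane, and Bate and Weigt \cite{BW} have proved quantitative absolute continuity results under quantitative hypotheses on Alberti representations or on associated vector measures. We know of no earlier answer to Question \ref{q:weights} in any dimension $n\geq2$.

\subsection{Lipschitz images of measures and of sets}

Admissible measures also arise as images of other measures. A \emph{PI space} is a complete metric space with a doubling measure and a Poincar\'e inequality. David and Eriksson-Bique \cite{DEB} study hypothetical Loewner metrics on their ``pillow space'' by collapsing that space onto a square and pushing the analytic structure forward. The step that makes this possible is the following theorem, which they attribute to Cheeger and David. (Lipschitz quotient maps are defined in Section \ref{sec:prelims}.)

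\begin{theorem}[{\cite[Theorem 1.8]{DEB}}]\label{thm:DEB}
Let $\phi$ be a Lipschitz quotient map from a PI space $(X,d,\mu)$ onto a metric space $(Y,\rho)$. If $\phi_*\mu$ is finite on some ball, then $(Y,\rho,\phi_*\mu)$ is a PI space.
\end{theorem}

The idea of its proof is to raise the exponent until the Poincar\'e inequality controls oscillations. Oscillation does not depend on a measure, and pulling a function back by a Lipschitz quotient map does not destroy it. We use this idea to extend our estimate from measures on $\R^n$ to Lipschitz quotients. The estimate itself compares two measures: we produce oscillation by means of Lebesgue measure, and then detect it with the measure of the PI space.

To produce the oscillation, we need Lipschitz maps that collapse a prescribed small set. This leads to a second question.

\begin{question}[Laczkovich \cite{La}]\label{q:La}
Let $K\subset\R^n$ be a measurable set of positive measure. Is there a Lipschitz map $\R^n\to\R^n$ that takes $K$ onto a ball?
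\end{question}

The case $n=1$ is elementary, and Preiss settled the case $n=2$; see \cite{Ma,ACP}. The question is recorded as open for $n\ge3$ in \cite{ACP}. Cs\"ornyei and Jones have announced related results on the structure of null sets, but we know of no published solution.

\subsection{New results}

Our main result is the following. Here $|E|$ is the Lebesgue measure of $E$.

\begin{theorem}\label{thm:main}
Let $(X,d,\mu)$ be a PI space and let $\phi\colon X\to\R^n$ be an $L$-Lipschitz quotient map. There are $C\geq 1$ and $\alpha\in(0,1)$, depending only on $n$, $L$ and the PI data of $X$, such that
\begin{equation}\label{eq:main}
\frac{\mu(B\cap\phi^{-1}(E))}{\mu(B)}\le C\left(\frac{|E|}{r^n}\right)^{\alpha}
\end{equation}
for every ball $B=B(x,r)\subset X$ and every Borel set $E\subset\R^n$.
\end{theorem}

The case of the identity map answers Question \ref{q:weights}.

\begin{corollary}\label{cor:weights}
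A Radon measure $\mu$ on $\R^n$ is admissible if and only if $d\mu=w\,dx$ with $w\in A_\infty$.
\end{corollary}

Theorem \ref{thm:main} does not require $\phi_*\mu$ to be locally finite. It therefore applies to blowups of Cheeger charts at almost every point, since these are Lipschitz quotient maps defined on PI spaces \cite{Ch,CKS}. For such maps it upgrades absolute continuity to higher integrability.

\begin{corollary}\label{cor:density}
In the setting of Theorem \ref{thm:main}, the measure $\phi_*(\mu|_B)$ has a density $w_B$ satisfying
\[
\left(\frac1{r^n}\int_{\R^n}w_B^{\gamma}\,dy\right)^{1/\gamma}\le C'\,\frac{\mu(B)}{r^n},
\]
where $\gamma>1$ and $C'$ depend only on $n$, $L$ and the PI data of $X$.
\end{corollary}

The Euclidean part of the proof also answers Question \ref{q:La}.

\begin{theorem}\label{thm:La}
For every $n\geq1$ and every measurable set $K\subset\R^n$ with $|K|>0$, there is a $1$-Lipschitz map $\R^n\to\R^n$ taking $K$ onto a closed ball of positive radius.
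\end{theorem}

\subsection{Organization of the paper and outline of the proof}

Section \ref{sec:prelims} collects background. In Section \ref{sec:collapse} we prove the following statement, in which $\omega_n$ is the measure of the unit ball.

\begin{theorem}\label{thm:collapse}
Let $\Omega$ be an open subset of an open ball $B\subset\R^n$. There is a $1$-Lipschitz map $f\colon\R^n\to\R^n$ such that
\begin{enumerate}[(i)]
\item $Df$ is symmetric and $0\le Df\le I$ almost everywhere,
\item $\det(I-Df)=0$ almost everywhere in $\Omega$,
\item $|f|\le 15\,(|\Omega|/\omega_n)^{1/n}$ on $\overline B$.
\end{enumerate}
\end{theorem}

Thus $\mathrm{id}-f$ is $1$-Lipschitz, sends $\Omega$ to a null set, and moves points of $B$ very little when $|\Omega|$ is small. The map $f$ is the gradient of a function obtained by alternating two convex envelope operations. The tools are classical: the Alexandrov--Bakelman--Pucci argument and the preservation of semiconcavity by convex envelopes; see \cite[Chapter 3]{CC} and \cite{KK}.

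In Section \ref{sec:iterate} we compose many such collapses. Each one reduces the derivative of the composition, and the reductions have a bounded sum. This gives the following.

\begin{proposition}\label{prop:family}
There is $c=c(n)>0$, and for each $k\in\N$ there is $\delta=\delta(n,k)>0$, with the following property. If $E\subset B(0,1)\subset\R^n$ is compact and $|E|\le\delta$, then there are smooth $1$-Lipschitz maps $g_1,\dots,g_k\colon\R^n\to\R^n$ such that
\begin{enumerate}[(i)]
\item $\sum_{j=1}^k\|Dg_j\|^2\le 2n$ everywhere,
\item for each $j$ and each $y\in E$ there is $t\in(0,2)$ with $\diam g_j(B(y,t))\ge ct$.
\end{enumerate}
\end{proposition}

In Section \ref{sec:main} we pull these maps back to $X$, as in the proof of Theorem \ref{thm:DEB}. By (ii) and the Poincar\'e inequality, each of the $k$ maps has energy at least a fixed multiple of $\mu(B\cap\phi^{-1}(E))$. By (i), their total energy is at most a fixed multiple of $\mu(B)$. The left side of \eqref{eq:main} is therefore $O(1/k)$, and a Calder\'on--Zygmund iteration gives the power law.

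Theorem \ref{thm:La} needs only Theorem \ref{thm:collapse}, and is proved in the Appendix.

\subsection{Remarks on exponents and on other targets}

Corollary \ref{cor:weights} does not describe the $p$-admissible measures for a fixed $p$. For $n\ge2$ and $a>-n$, the weight $|x|^a$ is $p$-admissible for every $p>1$ \cite{HKM}. Taking $a$ large shows that $A_\infty$ cannot be replaced by a class $A_q$ with $q$ depending only on $n$ and $p$. Letting $a\to-n$ shows that $\alpha$ cannot depend only on $n$, $L$ and $p$.

It also matters that the target is Euclidean. Schioppa \cite{Sch} found a metric space carrying mutually singular measures, each of which makes it a PI space.

\section{Notation, background, and preliminaries}\label{sec:prelims}

For a matrix $M$, we write $\|M\|$ for the Hilbert--Schmidt norm. Symmetric matrices are ordered as quadratic forms. We write $\osc_S u=\sup_S u-\inf_S u$.

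\subsection{Metrics and measures}

Open and closed balls are denoted by $B(x,r)$ and $\overline B(x,r)$. A Radon measure $\mu$ is \emph{doubling} if
\[
0<\mu(B(x,2r))\le C_\mu\,\mu(B(x,r))<\infty
\]
for all $x$ and all $r>0$. We use the \emph{$5r$-covering lemma}: in a separable metric space, a family of balls with bounded radii has a countable disjoint subfamily whose fivefold enlargements cover the union of the family.

A doubling measure $\mu$ on $\R^n$ is given by an \emph{$A_\infty$ weight} if there are $C,\alpha>0$ such that
\begin{equation}\label{eq:Ainfty}
\frac{\mu(E)}{\mu(B)}\le C\left(\frac{|E|}{|B|}\right)^\alpha
\end{equation}
for all balls $B$ and all Borel sets $E\subset B$. Every $A_\infty$ weight lies in $A_q$ for some $q\in(1,\infty)$ \cite{CF}, and every $A_q$ weight is $q$-admissible; see \cite{FKS} or \cite[Chapter 15]{HKM}.

\subsection{Mappings}

\begin{definition}
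Let $L\ge1$. A map $\phi\colon X\to Y$ is an \emph{$L$-Lipschitz quotient map} if, for all $x\in X$ and $r>0$,
\[
B(\phi(x),r/L)\subset\phi(B(x,r))\subset B(\phi(x),Lr).
\]
\end{definition}

Such a map is in particular $L$-Lipschitz. We also need a standard topological fact.

\begin{lemma}\label{lem:brouwer}
Let $0\le\eta<R$, and let $G\colon\overline B(0,R)\to\R^n$ be continuous with $|G-\mathrm{id}|\le\eta$. Then the image of $G$ contains $\overline B(0,R-\eta)$.
\end{lemma}
\begin{proof}
If $|y|\le R-\eta$, then $x\mapsto x-G(x)+y$ maps $\overline B(0,R)$ to itself. By Brouwer's theorem it has a fixed point $x$, and $G(x)=y$.
\end{proof}

\subsection{Poincar\'e inequalities}

For a Lipschitz function $u$, set
\[
\Lip[u](x)=\limsup_{r\to0}\ \sup_{y\in B(x,r)}\frac{|u(y)-u(x)|}{r}.
\]
For smooth functions on $\R^n$, this equals $|\nabla u(x)|$.

\begin{definition}
A complete metric measure space $(X,d,\mu)$ is a \emph{PI space} if $\mu$ is doubling and there are $p,C_P,\lambda\in[1,\infty)$ such that
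\begin{equation}\label{eq:PI}
\fint_{B(x,r)}|u-u_{B(x,r)}|\,d\mu\le C_P\,r\left(\fint_{B(x,\lambda r)}\Lip[u]^p\,d\mu\right)^{1/p}
\end{equation}
for all balls and all Lipschitz functions $u$. Here $u_B=\fint_Bu\,d\mu$. We call $C_\mu,p,C_P,\lambda$ the \emph{PI data}.
\end{definition}

By H\"older's inequality, $p$ can be increased in \eqref{eq:PI}. Taking $p>\max(2,\log_2C_\mu)$ and applying \cite[Theorem 5.1]{HK} gives the following form of Morrey's inequality.

\begin{theorem}[Haj\l asz--Koskela]\label{thm:HK}
Let $(X,d,\mu)$ be a PI space. There are $p\ge2$ and $C_M,\Lambda\ge1$, depending only on the PI data, such that
\[
\osc_{B(x,r)}u\le C_M\,r\left(\fint_{B(x,\Lambda r)}\Lip[u]^p\,d\mu\right)^{1/p}
\]
for all balls and all Lipschitz functions $u$. The conclusion for a given $u$ requires only the doubling property and \eqref{eq:PI}, on all balls, for that same $u$.
\end{theorem}

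\subsection{Convex functions}

From now on, $q(x)=|x|^2/2$. Suppose that $u\colon\R^n\to\R$ and $q-u$ are both convex. Then $u$ is $C^1$ and $\nabla u$ is $1$-Lipschitz. At almost every point $\nabla u$ is differentiable. At such a point $u$ has a second order Taylor expansion, with a symmetric Hessian satisfying $0\le D^2u\le I$. By the area formula,
\begin{equation}\label{eq:area}
|\nabla u(S)|\le\int_S\det D^2u\,dx\qquad\text{for open } S\subset\R^n.
\end{equation}

For continuous $u$, the function $q-u$ is convex if and only if
\begin{equation}\label{eq:semiconcave}
u(x+h)+u(x-h)\le 2u(x)+|h|^2\qquad\text{for all }x,h\in\R^n.
\end{equation}

\begin{lemma}\label{lem:outside}
Let $u\colon\R^n\to\R$ be convex, let $a$ be affine, and let $V$ be an open ball centered at $x$. If $u(x)\le a(x)$ and $u\ge a$ on $\partial V$, then $u\ge a$ on $\R^n\setminus V$.
\end{lemma}
\begin{proof}
Given $z\notin V$, choose $s\in(0,1]$ with $z'=sz+(1-s)x\in\partial V$. Then
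\[
0\le(u-a)(z')\le s(u-a)(z)+(1-s)(u-a)(x)\le s(u-a)(z).\qedhere
\]
\end{proof}

\section{Collapsing a set of small measure}\label{sec:collapse}

In this section we prove Theorem \ref{thm:collapse}. Its statement is invariant under translations and under the rescaling $f\mapsto Rf(\cdot/R)$, so we assume that $B=B(0,1)$. Set
\[
\rho=(|\Omega|/\omega_n)^{1/n}\le1,\qquad P(x)=\tfrac12\dist(x,\overline B(0,2))^2.
\]
The function $P$ is convex, and so is $(q-P)(x)=\sup_{|y|\le2}(x\cdot y-q(y))$.

\begin{definition}
Let $\cK$ be the class of functions $u\colon\R^n\to\R$, bounded below, with the following properties, where $m(u)=-\inf u$.
\begin{enumerate}
\item[(K1)] Both $u$ and $q-u$ are convex.
\item[(K2)] $P-m(u)\le u\le P$.
\item[(K3)] $\det D^2u=0$ almost everywhere in $\{u<P\}\setminus\Omega$.
\end{enumerate}
\end{definition}

Note that $P\in\cK$. We first show that no member of $\cK$ lies far below $P$.

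\begin{lemma}\label{lem:ABP}
If $u\in\cK$, then $m(u)\le15\rho$.
\end{lemma}
\begin{proof}
Write $m=m(u)$. We may assume $m>0$. By (K2), the set $D=\{u\le0\}$ is a compact subset of $\overline B(0,R)$, where $R=2+\sqrt{2m}$. Choose $x_0\in D$ with $u(x_0)=-m$.

Let $|\xi|<m/(2R)$, and let $x_1$ minimize $u(x)-\xi\cdot(x-x_0)$ over $D$. Then $u(x_1)\le-m+2R|\xi|<0$. Hence $x_1$ is an interior point of $D$, and $\nabla u(x_1)=\xi$. This shows that $\nabla u(\{u<0\})$ contains $B(0,m/(2R))$.

We have $\{u<0\}\subset\{u<P\}$ and $\det D^2u\le1$. Thus \eqref{eq:area} and (K3) give
\[
\omega_n\left(\frac m{2R}\right)^n\le\int_{\{u<0\}}\det D^2u\,dx\le|\Omega|,
\]
that is, $m\le(4+2\sqrt{2m})\rho$. Since $\rho\le1$, this forces $m<15$. Then $4+2\sqrt{2m}<15$, and the lemma follows.
\end{proof}

We next define an operation that lowers members of $\cK$. Given $u\in\cK$, write $\Phi=q-u$ and set
\[
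\widehat\Phi(x)=\sup\{a(x): a\text{ is affine and }a\le\Phi\text{ on }\R^n\setminus\Omega\}.
\]
As $\Phi$ is convex, $\widehat\Phi\ge\Phi$, with equality outside $\Omega$. The unit sphere misses $\Omega$, so on $B(0,1)$ the function $\widehat\Phi$ is at most the maximum of $\Phi$ on that sphere. Thus $\widehat\Phi$ is finite and convex, and hence continuous.

Put $v=q-\widehat\Phi$. Then $v$ is continuous and bounded below, $v\le u$, and $v=u$ outside $\Omega$. Let $Tu$ be the largest convex minorant of $v$:
\begin{equation}\label{eq:envelope}
Tu(x)=\inf\Big\{\sum_is_iv(x_i): s_i\ge0,\ \sum_is_i=1,\ \sum_is_ix_i=x\Big\},
\end{equation}
where the sums are finite. In particular,
\begin{equation}\label{eq:order}
Tu\le v\le u.
\end{equation}

\begin{lemma}\label{lem:T}
If $u\in\cK$, then $Tu\in\cK$.
\end{lemma}
\begin{proof}
Since $q-v$ is convex, $v$ satisfies \eqref{eq:semiconcave}. For any convex combination $x=\sum s_ix_i$, we therefore have
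\[
Tu(x+h)+Tu(x-h)\le\sum_is_i\big(v(x_i+h)+v(x_i-h)\big)\le2\sum_is_iv(x_i)+|h|^2.
\]
By \eqref{eq:envelope}, $Tu$ satisfies \eqref{eq:semiconcave}. This proves (K1).

Let $m'=-\inf v$. Then $m(Tu)=m'\ge m(u)$. Outside $\Omega$ we have $v=u\ge P-m'$. In $\Omega$ we have $P=0$, so again $v\ge P-m'$. Since $P-m'$ is convex, $Tu\ge P-m'$. Together with \eqref{eq:order}, this proves (K2).

For (K3), let $x\notin\Omega$ satisfy $Tu(x)<P(x)$. After discarding a null set, we may assume that $D^2u(x)$ and $D^2Tu(x)$ exist, and that $\det D^2u(x)=0$ if $u(x)<P(x)$. There are two cases.

Suppose first that $Tu(x)=v(x)$. Then $u(x)=Tu(x)<P(x)$, and $u-Tu$ has a minimum at $x$. Hence $0\le D^2Tu(x)\le D^2u(x)$. The larger matrix is singular, so the smaller one is too.

Suppose now that $Tu(x)<v(x)$, and assume for a contradiction that $D^2Tu(x)$ is positive definite. Let $\ell$ be the affine function tangent to $Tu$ at $x$. There are a small ball $V$ centered at $x$ and an $\epsilon>0$ such that $\ell+\epsilon\le v$ on $V$ and $\ell+\epsilon\le Tu$ on $\partial V$. By Lemma \ref{lem:outside}, $\ell+\epsilon\le Tu\le v$ outside $V$. So $\ell+\epsilon$ is a convex minorant of $v$ that exceeds $Tu$ at $x$, which is impossible.
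\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
Let $u_0=P$ and $u_{k+1}=Tu_k$. By \eqref{eq:order} and Lemmas \ref{lem:ABP} and \ref{lem:T}, the functions $u_k$ decrease to a function $u$ that satisfies (K1) and
\[
P-15\rho\le u\le P.
\]
By Dini's theorem, the convergence is locally uniform. Set $f=\nabla u$. Then $f$ is $1$-Lipschitz and (i) holds.

If $|x|\le1$ and $e$ is a unit vector, then $P(x)=P(x+e)=0$. Convexity gives
\[
f(x)\cdot e\le u(x+e)-u(x)\le15\rho,
\]
which proves (iii).

For (ii), write $\Phi_k=q-u_k$ and $\Phi=q-u$. By \eqref{eq:order},
\[
\Phi_k\le\widehat\Phi_k\le\Phi_{k+1}\le\Phi.
\]
Suppose that $D^2\Phi(x)=I-Df(x)$ exists and is positive definite at some $x\in\Omega$. Let $\ell$ be the affine function tangent to $\Phi$ at $x$. There are a ball $V\subset\Omega$ centered at $x$ and an $\epsilon>0$ with $\Phi\ge\ell+2\epsilon$ on $\partial V$. For large $k$ we then have $\Phi_k\ge\ell+\epsilon$ on $\partial V$, while $\Phi_k(x)\le\ell(x)$.

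By Lemma \ref{lem:outside}, $\ell+\epsilon\le\Phi_k$ outside $V$, and in particular outside $\Omega$. Thus $\ell+\epsilon$ is one of the affine functions in the definition of $\widehat\Phi_k$, and
\[
\Phi(x)\ge\widehat\Phi_k(x)\ge\ell(x)+\epsilon=\Phi(x)+\epsilon.
\]
This contradiction proves (ii).
\end{proof}

The measures in Theorem \ref{thm:main} are not known in advance to be absolutely continuous, so we will work with a smooth version of this result.

\begin{corollary}\label{cor:smooth}
Let $K\subset\R^n$ be compact with $|K|>0$, and let $R>0$. There is a smooth map $f\colon\R^n\to\R^n$ such that $Df$ is symmetric with $0\le Df\le I$ everywhere, $\dive f\ge1$ on $K$, and $|f|\le30(|K|/\omega_n)^{1/n}$ on $\overline B(0,R)$.
\end{corollary}
\begin{proof}
Choose a bounded open set $\Omega\supset K$ with $|\Omega|\le2|K|$. Apply Theorem \ref{thm:collapse} in a ball containing $\Omega$ and $\overline B(0,R+1)$. At almost every point of $\Omega$, the derivative of the resulting map has nonnegative eigenvalues, one of which equals $1$. Its trace is therefore at least $1$ there. Now convolve with a nonnegative mollifier supported in a ball of radius less than $\min(1,\dist(K,\R^n\setminus\Omega))$.
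\end{proof}

\section{Iterating the collapse}\label{sec:iterate}

In this section we prove Proposition \ref{prop:family}. For $\eta\in[0,1]$, call $U\colon\R^n\to\R^n$ an \emph{$\eta$-deformation} if it is smooth, injective and $1$-Lipschitz, has positive Jacobian, and satisfies $|U-\mathrm{id}|\le\eta$ on $\overline B(0,2)$.

The next lemma is the inductive step. A deformation may compress the set $E$ severely, but it compresses suitable larger balls only by a bounded factor, and the union of these balls is still small.

\begin{lemma}\label{lem:step}
There are constants $c,\eta_*\in(0,1)$ and $C_0\ge1$, depending only on $n$, with the following property. Let $U$ be an $\eta$-deformation, let $\delta>0$ satisfy $\eta+\delta\le\eta_*$, and let $E\subset B(0,1)$ be a nonempty compact set with $|E|\le\delta$. Then there is a smooth map $f\colon\R^n\to\R^n$ such that
\begin{enumerate}[(a)]
\item $Df$ is symmetric and $0\le Df\le I$,
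\item $|f|\le C_0(\eta+\delta)^{1/n}$ on $\overline B(0,3)$,
\item for each $y\in E$ there is $t\in(0,2)$ with $\diam (f\circ U)(B(y,t))\ge ct$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J=\det DU$, so that $0<J\le1$. By Lemma \ref{lem:brouwer},
\[
\int_{B(0,2)}J\,dx=|U(\overline B(0,2))|\ge\omega_n(2-\eta)^n.
\]
Choose an open set $V\supset E$ with $|V|\le2\delta$, and put $h=(1-J)\mathbf 1_{B(0,2)}+\mathbf 1_V$. Then $h\ge0$ and
\[
H:=\int h\,dx\le n2^{n-1}\omega_n\eta+2\delta.
\]
We choose $\eta_*$ so small that $H<\omega_n/2$.

Let $y\in E$. The average of $h$ over $B(y,t)$ is continuous in $t$. It is at least $1$ for small $t$, and less than $1/2$ for $t=1$. Hence it equals $1/2$ for some $t\in(0,1)$. By compactness, $E$ is covered by finitely many balls $B_i=B(y_i,t_i)$ with $t_i<1$, $\overline B_i\subset B(0,2)$, and
\begin{equation}\label{eq:stop}
\int_{B_i}h\,dx=\tfrac12|B_i|.
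\end{equation}
By \eqref{eq:stop} and the $5r$-covering lemma, $|\bigcup_iB_i|\le2\cdot5^nH$.

Set $S_i=U(\overline B_i)$ and $K=\bigcup_iS_i$. Since $U$ is injective and $1-J\le h$ on $B_i$, we have
\begin{equation}\label{eq:Si}
|S_i|=\int_{B_i}J\,dx\ge\tfrac12\omega_nt_i^n.
\end{equation}
Since $U$ is $1$-Lipschitz, $\diam S_i\le2t_i$ and $|K|\le2\cdot5^nH$. Let $f$ be given by Corollary \ref{cor:smooth} for $K$ and $R=3$. Then (a) and (b) hold.

For (c), write $f=(f^1,\dots,f^n)$ and fix an index $l$. By (a), $\partial_lf^l\ge0$. Consider a line parallel to the $l$th axis that meets $S_i$. The integral of $\partial_lf^l$ over its intersection with $S_i$ is at most the increment of $f^l$ between the first and last points of that intersection. It is therefore at most $\diam f(S_i)$. The projection of $S_i$ along this axis lies in a cube of side $2t_i$. By Fubini's theorem and \eqref{eq:Si},
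\[
\tfrac12\omega_nt_i^n\le|S_i|\le\int_{S_i}\dive f\,dx\le n(2t_i)^{n-1}\diam f(S_i).
\]
Each $y\in E$ lies in some $B_i$, and then $\overline B_i\subset B(y,2t_i)$. So (c) holds with $t=2t_i$ and $c=\omega_n/(n2^{n+1})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
We may assume that $E\ne\emptyset$. For $\delta>0$, define
\[
\eta_0=0,\qquad\eta_j=\eta_{j-1}+C_0(\eta_{j-1}+\delta)^{1/n}.
\]
For fixed $k$, we have $\eta_k\to0$ as $\delta\to0$. Choose $\delta=\delta(n,k)$ with $\eta_k+\delta\le\eta_*$.

Let $U_0=\mathrm{id}$. Suppose that $1\le j\le k$ and that $U_{j-1}$ is an $\eta_{j-1}$-deformation. Let $f_j$ be given by Lemma \ref{lem:step} for $U_{j-1}$, and set
\[
g_j=f_j\circ U_{j-1},\qquad U_j=(\mathrm{id}-\tfrac12f_j)\circ U_{j-1}.
\]
The map $\mathrm{id}-\frac12f_j$ is injective, because $\frac12f_j$ is $\frac12$-Lipschitz. Its derivative is symmetric with eigenvalues in $[\frac12,1]$. Also $U_{j-1}(\overline B(0,2))\subset\overline B(0,3)$. Hence $U_j$ is an $\eta_j$-deformation, by Lemma \ref{lem:step}(b), and the induction continues.

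Each $g_j$ is smooth and $1$-Lipschitz, and property (ii) is Lemma \ref{lem:step}(c).

For (i), fix $y\in\R^n$ and write $A=Df_j(U_{j-1}(y))$ and $M=DU_{j-1}(y)$. Since $A^2\le A$,
\[
(I-\tfrac12A)^2=I-A+\tfrac14A^2\le I-\tfrac34A^2.
\]
(This is a form of the usual inequality for firmly nonexpansive maps.) Applying it to each column of $M$ gives
\[
\|DU_j(y)\|^2=\|(I-\tfrac12A)M\|^2\le\|DU_{j-1}(y)\|^2-\tfrac34\|Dg_j(y)\|^2.
\]
We sum over $j$ and use $\|DU_0\|^2=n$ to obtain $\sum_j\|Dg_j(y)\|^2\le4n/3$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:weights} and \ref{cor:density}}\label{sec:main}

Throughout this section, $(X,d,\mu)$ and $\phi$ are as in Theorem \ref{thm:main}. The constants $p,C_M,\Lambda$ come from Theorem \ref{thm:HK}, and $c$ comes from Proposition \ref{prop:family}. The symbol $\lesssim$ hides constants that depend only on $n$, $L$ and the PI data.

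The first lemma is the step that we take from the Appendix of \cite{DEB}.

\begin{lemma}\label{lem:transfer}
Let $g\colon\R^n\to\R^n$ be smooth and $1$-Lipschitz. If $x\in X$ and $t>0$ satisfy $\diam g(B(\phi(x),t))\ge ct$, then
\[
\mu(B(x,\Lambda Lt))\lesssim\int_{B(x,\Lambda Lt)}\|Dg\|^2\circ\phi\,d\mu.
\]
\end{lemma}
\begin{proof}
Choose a unit vector $e$ such that $e\cdot g$ has oscillation at least $ct/2$ on $B(\phi(x),t)$, and let $u=(e\cdot g)\circ\phi$. Since $\phi(B(x,Lt))\supset B(\phi(x),t)$, we have $\osc_{B(x,Lt)}u\ge ct/2$.

Since $\phi$ is $L$-Lipschitz, $\Lip[u]\le L\min(1,\|Dg\|\circ\phi)$. As $p\ge2$, it follows that $\Lip[u]^p\le L^p\,\|Dg\|^2\circ\phi$. Theorem \ref{thm:HK} now gives
\[
\frac{ct}2\le C_ML^2t\left(\fint_{B(x,\Lambda Lt)}\|Dg\|^2\circ\phi\,d\mu\right)^{1/p}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:small}
For every $\epsilon>0$ there is $\delta>0$, depending only on $\epsilon$, $n$, $L$ and the PI data, with the following property. If $B=B(x_0,r)\subset X$, and $E\subset\R^n$ is a Borel set with $|E|\le\delta r^n$, then
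\[
\mu(B\cap\phi^{-1}(E))\le\epsilon\mu(B).
\]
\end{lemma}
\begin{proof}
Rescaling $X$ and $\R^n$ by the same factor changes neither $L$ nor the PI data. After doing so and translating, we may assume that $r=1/L$ and $\phi(x_0)=0$. Then $\phi(B)\subset B(0,1)$.

Let $k\in\N$, and take $\delta=\delta(n,k)$ from Proposition \ref{prop:family}. Let $F\subset B\cap\phi^{-1}(E)$ be compact. Then $\phi(F)$ is a compact subset of $B(0,1)$ of measure at most $\delta$. Let $g_1,\dots,g_k$ be the maps that the proposition provides for $\phi(F)$.

Fix $j$. By Proposition \ref{prop:family}(ii), each $x\in F$ is the center of a ball $B(x,\Lambda Lt)$, with $t<2$, on which the conclusion of Lemma \ref{lem:transfer} holds for $g_j$. All these balls lie in $B'=B(x_0,(1+2\Lambda L^2)r)$. By the $5r$-covering lemma and doubling,
\[
\mu(F)\lesssim\int_{B'}\|Dg_j\|^2\circ\phi\,d\mu.
\]
Summing over $j$ and using Proposition \ref{prop:family}(i), we get
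\[
k\,\mu(F)\lesssim\mu(B')\lesssim\mu(B).
\]
The implied constants do not depend on $k$, so for $k$ large enough $\mu(F)\le\epsilon\mu(B)$. The lemma follows by inner regularity.
\end{proof}

It remains to improve Lemma \ref{lem:small} to a power law. This is the usual iteration from the theory of weights \cite{CF}, carried out through $\phi$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta$ be given by Lemma \ref{lem:small} for $\epsilon=1/(2C_\mu^3)$. Set
\[
\theta=\min\left(\frac12,\frac{\delta}{\omega_nL^n}\right),\qquad\beta=\frac{5^n}\theta,\qquad\alpha=\frac{\log2}{\log\beta}\in(0,1).
\]

\begin{claim}\label{claim:iterate}
Let $V\subset\R^n$ be open with $0<|V|<\infty$, and put $\tau(V)=(|V|/(\theta\omega_n))^{1/n}$. There is an open set $V^*\supset V$ with $|V^*|\le\beta|V|$ such that, for all $x_0\in X$ and $R>0$,
\[
\mu\big(B(x_0,R)\cap\phi^{-1}(V)\big)\le\tfrac12\,\mu\big(B(x_0,R+\tau(V))\cap\phi^{-1}(V^*)\big).
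\]
\end{claim}
\begin{proof}
For each $y\in V$, continuity gives a radius $t(y)>0$ with
\[
|V\cap B(y,t(y))|=\theta\,|B(y,t(y))|.
\]
Then $t(y)\le\tau(V)$. Let $V^*=\bigcup_{y\in V}B(y,t(y))$. The $5r$-covering lemma gives $|V^*|\le\beta|V|$.

For $x\in B(x_0,R)\cap\phi^{-1}(V)$, put $r_x=t(\phi(x))/L$. Then
\[
\phi(B(x,r_x))\subset B(\phi(x),Lr_x)\subset V^*,\qquad|V\cap B(\phi(x),Lr_x)|\le\delta r_x^n.
\]
By Lemma \ref{lem:small} and doubling,
\[
\mu\big(B(x,r_x)\cap\phi^{-1}(V)\big)\le\epsilon\,\mu(B(x,r_x))\le\tfrac12\,\mu(B(x,r_x/5)).
\]
The balls $B(x,r_x/5)$ lie in $B(x_0,R+\tau(V))\cap\phi^{-1}(V^*)$. Apply the $5r$-covering lemma to them, and sum the last inequality over the resulting disjoint subfamily.
\end{proof}

Now fix $B=B(x_0,r)$. By outer regularity, it suffices to prove \eqref{eq:main} for nonempty open sets $E$. If $|E|>\theta\omega_nr^n$, then \eqref{eq:main} holds for any $C\ge(\theta\omega_n)^{-\alpha}$. Otherwise, let $N\ge0$ be the largest integer with $\beta^N|E|\le\theta\omega_nr^n$.

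Define $V_0=E$ and $V_{i+1}=V_i^*$. Then $|V_i|\le\beta^i|E|$, and so
\[
\sum_{i=0}^{N-1}\tau(V_i)\le r\sum_{i=0}^{N-1}\beta^{(i-N)/n}\le r\sum_{l=1}^\infty5^{-l}<r.
\]
Applying Claim \ref{claim:iterate} $N$ times gives
\[
\mu(B\cap\phi^{-1}(E))\le2^{-N}\mu(B(x_0,2r))\le C_\mu2^{-N}\mu(B).
\]
Finally, by the maximality of $N$,
\[
2^{-N}=2\,\beta^{-(N+1)\alpha}\le2\left(\frac{|E|}{\theta\omega_nr^n}\right)^{\alpha}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weights}]
That $A_\infty$ weights are admissible was recalled in Section \ref{sec:prelims}. Conversely, let $\mu$ be admissible, and take $X=\R^n$ and $\phi=\mathrm{id}$. The proof of Theorem \ref{thm:main} uses the Poincar\'e inequality only in Lemma \ref{lem:transfer}, where it is now applied to smooth functions. Hence \eqref{eq:main} holds, and it gives \eqref{eq:Ainfty}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
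After rescaling, we may assume that $r=1$ and $\mu(B)=1$. By \eqref{eq:main}, the measure $\phi_*(\mu|_B)$ is absolutely continuous. Its density $w_B$ vanishes outside a ball of radius $L$. For $s>0$, apply \eqref{eq:main} to $E_s=\{w_B>s\}$ to get $s|E_s|\le C|E_s|^\alpha$. Thus
\[
|E_s|\le\min\big(\omega_nL^n,(C/s)^{1/(1-\alpha)}\big).
\]
Integrating against $\gamma s^{\gamma-1}\,ds$ proves the corollary for any fixed $\gamma\in(1,1/(1-\alpha))$.
\end{proof}

\section*{Appendix: Lipschitz maps onto balls}

Here we deduce Theorem \ref{thm:La} from Theorem \ref{thm:collapse}. The reduction to collapsing the complement near a density point is the one used in the planar case; see \cite{ACP}.

\begin{proof}[Proof of Theorem \ref{thm:La}]
Choose a compact set $K'\subset K$ of positive measure. By the Lebesgue density theorem, after translating and rescaling we may assume that the open set $\Omega=B(0,1)\setminus K'$ satisfies $|\Omega|\le30^{-n}\omega_n$.

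Let $f$ be given by Theorem \ref{thm:collapse}, and put $G=\mathrm{id}-f$. By (i), $G$ is $1$-Lipschitz. By (iii), $|G-\mathrm{id}|\le1/2$ on $\overline B(0,1)$. Lemma \ref{lem:brouwer} therefore gives
\[
\overline B(0,\tfrac12)\subset G(K')\cup G(\Omega)\cup G(\partial B(0,1)).
\]
The set $G(\Omega)$ is null by (ii) and the area formula, and $G(\partial B(0,1))$ is null because $G$ is Lipschitz. Hence the compact set $G(K')$ contains almost every point of $\overline B(0,\frac12)$, and so it contains all of them.

Compose $G$ with the nearest point projection onto $\overline B(0,\frac12)$. The result is a $1$-Lipschitz map that takes $K$ onto this ball.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Differentiability of Lipschitz functions, structure of null sets, and other problems}, Proceedings of the International Congress of Mathematicians (Hyderabad, 2010), Vol. III, 1379--1394.

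\bibitem{BO} D. Bate and T. Orponen, \emph{Quantitative absolute continuity of planar measures with two independent Alberti representations}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{BW} D. Bate and J. Weigt, \emph{Alberti representations, rectifiability of metric spaces and higher integrability of measures satisfying a PDE}, preprint, 2025.

\bibitem{BBK} J. Bj\"orn, S. Buckley and S. Keith, \emph{Admissible measures in one dimension}, Proc. Amer. Math. Soc. 134 (2006), 703--705.

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem{CKS} J. Cheeger, B. Kleiner and A. Schioppa, \emph{Infinitesimal structure of differentiability spaces, and metric differentiation}, Anal. Geom. Metr. Spaces 4 (2016), 104--159.

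\bibitem{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974), 241--250.

\bibitem{DEB} G. C. David and S. Eriksson-Bique, \emph{Analytically one-dimensional planes and the Combinatorial Loewner Property}, arXiv preprint, 2024.

\bibitem{DMR} G. De Philippis, A. Marchese and F. Rindler, \emph{On a conjecture of Cheeger}, in Measure theory in non-smooth spaces, De Gruyter, 2017, 145--155.

\bibitem{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. (2) 184 (2016), 1017--1039.

\bibitem{FKS} E. Fabes, C. Kenig and R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982), 77--116.

\bibitem{HK} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000), no. 688.

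\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Dover, 2006.

\bibitem{KK} B. Kirchheim and J. Kristensen, \emph{Differentiability of convex envelopes}, C. R. Acad. Sci. Paris S\'er. I Math. 333 (2001), 725--728.

\bibitem{La} M. Laczkovich, \emph{Paradoxical decompositions using Lipschitz functions}, Real Anal. Exchange 17 (1991--92), 439--443.

\bibitem{Ma} J. Matou\v sek, \emph{On Lipschitz mappings onto a square}, in The mathematics of Paul Erd\H os II, Springer, 1997, 303--309.

\bibitem{Sch} A. Schioppa, \emph{Poincar\'e inequalities for mutually singular measures}, Anal. Geom. Metr. Spaces 3 (2015), 40--45.

\end{thebibliography}

\end{document}
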